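# Duality of metric entropy in arbitrary Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pietsch's duality conjecture for entropy numbers was disproved in 2026. We show that duality nevertheless holds for every operator between Banach spaces, with a logarithmic loss that does not depend on the dimension: $e_{Ck\log 2k}(u^*)\le C\log(2k)\,e_k(u)$. We also determine exactly which changes of index make the conjecture true. An inequality $e_{\phi(k)}(u^*)\le a\,e_k(u)$ holds universally if and only if $\liminf \log\phi(k)/\log k>1$. Finally, there is no loss for regular decay faster than $1/k$. In particular, for $p<1$ the entropy numbers of $u$ lie in $\ell_p$ if and only if those of $u^*$ do.

## 1. Introduction

Let $N(K,T)$ be the least number of translates of $T$ needed to cover $K$. The entropy numbers of a bounded operator $u:X\to Y$ between Banach spaces are
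$$e_k(u)=\inf\{\varepsilon>0: N(uB_X,\varepsilon B_Y)\le 2^{k-1}\}.$$
The index $k\ge1$ need not be an integer. Convex bodies are origin-symmetric, $K^\circ$ is the polar of $K$, and $\log=\log_2$. Scalars are real. The duality results for complex spaces follow by restricting scalars.

In 1972 Pietsch [P] asked whether there are universal constants $a,b$ such that
$$e_{bk}(u^*)\le a\,e_k(u)\qquad\text{for all }u\text{ and }k.\tag{1}$$
Equivalently, is $\log N(K,aT)\le b\log N(T^\circ,K^\circ)$ for all convex bodies in all dimensions?

### Previous results

* Artstein, Milman and Szarek [AMS] proved (1) when $X$ or $Y$ is a Hilbert space. With Tomczak-Jaegermann [AMST] they extended this to K-convex spaces, with constants depending on the K-convexity constant. Equivalence of symmetric norms of the two entropy sequences had been proved earlier in the same two settings [T, BPST].
* For arbitrary bodies in $\mathbb R^n$, König and Milman [KM] proved $N(K,T)\le C^nN(T^\circ,K^\circ)$. E. Milman [M], building on [AMS, BPST], proved
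$$\log N(K,\,C\log(1+n)\,T)\le C\log(1+n)\log\log(2+n)\,\log N(T^\circ,K^\circ).\tag{2}$$
Both estimates degenerate in infinite dimensions.
* OpenAI [O] disproved (1) in September 2026.

This leaves open how far the entropy of a general operator can be from that of its adjoint.

### New results

**Theorem A (dimension-free duality).** *Let $k,h\ge1$ be integers.*

*(a) If $K,T\subset\mathbb R^n$ are convex bodies with $N(T^\circ,K^\circ)\le2^k$, then*
$$\log N(K,112\,h\,T)\le 31\,h\,k^{1+1/h}.$$

*(b) Every operator $u$ between Banach spaces satisfies*
$$e_{32hk^{1+1/h}}(u^*)\le448\,h\,e_k(u).$$
*In particular,*
$$e_{64k\log 2k}(u^*)\le448\log(2k)\,e_k(u).\tag{3}$$
*The same inequalities hold with $u$ and $u^*$ interchanged.*

If only a constant change of scale is allowed, a power loss in the index is unavoidable.

**Theorem B (a power loss is necessary).** *For all integers $L\ge2$ and $k$ with $\log k\ge27^{L+1}$, there is an operator $u$ between finite-dimensional spaces such that*
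$$e_k(u)\le 8/L\qquad\text{and}\qquad e_{k^{1+\delta}}(u^*)\ge1,\qquad\text{where }\delta=9^{-L-1}.$$

Together, these theorems identify the true form of (1).

**Corollary 1.** *For $\phi:\mathbb N\to[1,\infty)$ the following are equivalent.*

1. *There is a constant $a$ such that $e_{\phi(k)}(u^*)\le a\,e_k(u)$ for all $u$ and $k$.*
2. $\liminf_{k\to\infty}\log\phi(k)/\log k>1$.

**Corollary 2.** *Every operator has the same polynomial order of entropy as its adjoint: the sequences $-\log e_k(u)/\log k$ and $-\log e_k(u^*)/\log k$ have the same lower limit and the same upper limit. For every $\alpha>0$,*
$$e_k(u)=O(k^{-\alpha})\quad\Longrightarrow\quad e_k(u^*)=O(k^{-\alpha}\log^{1+\alpha}k).$$

For $\alpha>1$ we remove the logarithms. Let $1<\alpha\le\gamma<\infty$. Call a positive sequence $w$ *$(\alpha,\gamma)$-regular* if $j^\alpha w_j$ is nonincreasing and $j^\gamma w_j$ is nondecreasing.

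**Theorem C (duality without loss).** *Let $u$ be an operator between arbitrary Banach spaces, and let $w$ be $(\alpha,\gamma)$-regular.*

*(a) If $e_j(u)\le w_j$ for all $j$, then $e_j(u^*)\le C(\alpha,\gamma)w_j$ for all $j$. The same holds with $u$ and $u^*$ interchanged.*

*(b) We have $e_j(u)\asymp w_j$ if and only if $e_j(u^*)\asymp w_j$.*

*(c) For $0<p<1$ and $0<q\le\infty$, the Lorentz $\ell_{p,q}$ quasi-norms of $(e_j(u))$ and $(e_j(u^*))$ are equivalent, with constants depending only on $p$ and $q$.*

Theorem C follows from [AMS] and a factorization through Hilbert space that loses no entropy. If $X$ and $Y$ are norms on the same space $\mathbb R^n$, write $e_j(X,Y)$ for the entropy numbers of the identity $X\to Y$.

**Theorem D (factorization).** *Let $w$ be $(\alpha,\gamma)$-regular, and suppose $e_j(X,Y)\le w_j$ for all $j$. Then there is a Euclidean norm $H$ on $\mathbb R^n$ such that*
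$$\max\{e_j(X,H),\,e_j(H,Y)\}\le C(\alpha,\gamma)\sqrt{w_j}\qquad\text{for all }j.$$

The case $X=Y$, $w_j=C_\alpha(n/j)^\alpha$ is the covering form of Pisier's theorem on regular M-ellipsoids [Pi2].

Two questions are not settled here. First, the best factor in (3) lies between $c\log\log k$ and $C\log 2k$. Second, for $p\ge1$ we obtain Theorem C(c) only up to the logarithmic loss in (3).

## 2. Preliminaries

We use the elementary properties
$$e_1(u)=\|u\|,\qquad e_{i+j-1}(u+v)\le e_i(u)+e_j(v),\qquad e_{i+j-1}(uv)\le e_i(u)e_j(v).$$
The following standard reduction lets us work in finite dimensions and treat $u$ and $u^*$ symmetrically.

**Lemma 3.** *Let $(v,v')$ be $(u,u^*)$ or $(u^*,u)$, and suppose $e_m(v)>t>0$. Then there are norms $E,F$ on some $\mathbb R^n$ such that*
$$e_m(E,F)\ge t/2\qquad\text{and}\qquad e_k(F^*,E^*)\le2e_k(v')\quad\text{for all }k.$$

*Proof.* Let $A$ and $B$ be the unit balls of the domains of $v$ and $v'$. The form $\langle ux,y^*\rangle$ gives a pairing $[\cdot,\cdot]$ of these domains with
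$$\|va\|=\sup_{b\in B}[a,b],\qquad \|v'b\|=\sup_{a\in A}[a,b].$$
Choose a finite family of more than $2^{m-1}$ points $a_i\in A$, and points $b_{ij}\in B$, with $[a_i-a_j,b_{ij}]>t$ for $i\ne j$.

Divide the spans of the $a_i$ and of the $b_{ij}$ by the null spaces of the restricted pairing. This gives two finite-dimensional spaces in duality. Let the unit balls of $E$ and $F^*$ be the absolutely convex hulls of the images of the $a_i$ and of the $b_{ij}$, respectively.

The $a_i$ remain more than $t$ apart in $F$, so $e_m(E,F)\ge t/2$. A cover of $v'B$ by balls of radius $s$ gives a cover of $B_{F^*}$ by equally many sets of $E^*$-diameter at most $2s$. ∎

## 3. Proof of Theorem A

The idea is to represent a random point $\xi\in K$ approximately as the barycenter of another random point $U$ that carries little information about $\xi$. A net of $T^\circ$ provides such a representation with information of order $k$. Conditioning on fewer than $b$ net points then divides the information by $b$, at a bounded cost in accuracy. When almost no information is left, $\xi$ is approximately determined by the net points on which we conditioned.

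We write $D(\nu\|\pi)$ for relative entropy and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information, both with natural logarithms. We use the chain rule, Pinsker's inequality $\|\nu-\pi\|_1\le\sqrt{2D(\nu\|\pi)}$, and the Gibbs variational formula
$$\ln\int e^f\,d\pi=\max_\nu\Big\{\int f\,d\nu-D(\nu\|\pi)\Big\}.\tag{4}$$
All measures are finitely supported. The pigeonhole use of the chain rule in Step 2 is the familiar entropy-increment device.

**Proposition 4.** *Let $k,h\ge1$ be integers and $R\ge1$. If $K\subset RT$ and $N(T^\circ,K^\circ)\le2^k$, then*
$$\log N(K,(8h+16)T)\le1+hk\,(kR^2)^{1/h}.$$

*Proof.* Let $\|\cdot\|$ be the norm with unit ball $T$. Fix $G$ with $|G|\le2^k$ and $T^\circ\subset G+K^\circ$. Let $S\subset K$ be a maximal set with pairwise distances greater than $8h+16$. It suffices to bound $|S|$.

Let $\xi$ be uniform on $S$. A *label* is a function $Z$ of $\xi$, and $|Z|$ denotes the number of its values. For an $S$-valued random variable $U$ jointly distributed with $\xi$, put
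$$r(U)=\mathbb E\,\big\|\xi-\mathbb E[U\mid\xi]\big\|.$$
For $\lambda>0$ define
$$\Phi(\lambda,Z)=\min_U\Big\{r(U)+\frac1\lambda I(U;\xi\mid Z)\Big\}.$$
The minimum is taken over the compact set of Markov kernels from $S$ to $S$.

**Step 1.** *For every $\lambda$, $Z$ and $U$ there is a $G$-valued label $g$ such that*
$$\Phi(\lambda,Z)\le r(U)+2+\frac1\lambda I(U;g\mid Z).\tag{5}$$

Let $\pi_z$ be the law of $U$ given $Z=z$, and put
$$\Lambda_z(y)=\frac1\lambda\ln\sum_{s\in S}e^{\lambda\langle s,y\rangle}\pi_z(s).$$
Write $\bar\nu$ for the barycenter of a probability measure $\nu$. For $x\in S$ and $z=Z(x)$ we have
$$\min_{\nu\ll\pi_z}\Big\{\|x-\bar\nu\|+\frac1\lambda D(\nu\|\pi_z)\Big\}
=\max_{y\in T^\circ}\big\{\langle x,y\rangle-\Lambda_z(y)\big\}.\tag{6}$$
Indeed, the function $\langle x-\bar\nu,y\rangle+D(\nu\|\pi_z)/\lambda$ is continuous, convex in $\nu$ and affine in $y$, on a product of compact convex sets. The minimax theorem and (4) give (6).

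Let $\nu_x$ and $y(x)$ attain the two sides of (6). Let $U'$ have conditional law $\nu_x$ given $\xi=x$. Since $I(U';\xi\mid Z)\le\mathbb E\,D(\nu_\xi\|\pi_Z)$, testing $\Phi$ with $U'$ gives
$$\Phi(\lambda,Z)\le\mathbb E\big[\langle\xi,y(\xi)\rangle-\Lambda_Z(y(\xi))\big]
\le r(U)+\mathbb E\big[\langle U,y(\xi)\rangle-\Lambda_Z(y(\xi))\big].$$
The second inequality holds because $y(\xi)\in T^\circ$ is a function of $\xi$.

Choose $g=g(\xi)\in G$ with $y(\xi)-g\in K^\circ$. Since $S\subset K$, replacing $y(\xi)$ by $g$ changes each of the two terms in the last expectation by at most $1$. Finally, (4) applied conditionally on $(Z,g)$ gives
$$\mathbb E\big[\langle U,g\rangle-\Lambda_Z(g)\big]\le\frac1\lambda I(U;g\mid Z).$$
This proves (5).

**Step 2.** *For every $\lambda$, $Z$ and integer $b\ge1$ there is a label $Z'$ with*
$$|Z'|\le2^{k(b-1)}|Z|\qquad\text{and}\qquad\Phi(\lambda,Z')\le\Phi(b\lambda,Z)+2.\tag{7}$$

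Let $U$ attain $\Phi(b\lambda,Z)$, and put $Z_0=Z$. Given $Z_t$, apply Step 1 to $(\lambda,Z_t,U)$ to obtain $g_t$, and put $Z_{t+1}=(Z_t,g_t)$. The variable $U$ stays the same throughout, so the chain rule gives
$$\sum_{t=0}^{b-1}I(U;g_t\mid Z_t)=I(U;Z_b\mid Z)\le I(U;\xi\mid Z).$$
By (5), for some $t\le b-1$,
$$\Phi(\lambda,Z_t)\le r(U)+2+\frac{I(U;\xi\mid Z)}{b\lambda}=\Phi(b\lambda,Z)+2.$$
Take $Z'=Z_t$.

**Step 3.** Apply (5) with $Z$ constant, $U=\xi$ and $\lambda=k$. Since $I(\xi;g)\le\ln|G|\le k$, we get $\Phi(k,\mathrm{const})\le3$.

Now apply (7) $h$ times with $b=\lceil(kR^2)^{1/h}\rceil$. This gives a label $Z$ such that
$$\log|Z|\le hk(kR^2)^{1/h}\qquad\text{and}\qquad\Phi(\lambda,Z)\le2h+3,\quad\text{where }\lambda=kb^{-h}\le R^{-2}.$$
For probability measures $\nu,\pi$ on $S\subset RT$, Pinsker's inequality gives
$$\|\bar\nu-\bar\pi\|\le R\sqrt{2D(\nu\|\pi)}\le\frac{D(\nu\|\pi)}\lambda+\frac{\lambda R^2}2.$$
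Let $U$ attain $\Phi(\lambda,Z)$, and apply this to the laws of $U$ given $\xi$ and given $Z$. Taking expectations, we obtain
$$\mathbb E\,\big\|\xi-\mathbb E[U\mid Z]\big\|\le\Phi(\lambda,Z)+\tfrac12\le2h+4.$$
By Markov's inequality, at least half of $S$ is covered by $|Z|$ balls of radius $4h+8$. Each such ball contains at most one point of $S$. Hence $|S|\le2|Z|$. ∎

The next lemma removes the dependence on $R$.

**Lemma 5.** *Let $k\ge1$ be an integer with $N(T^\circ,K^\circ)\le2^k$. Then there is a convex body $K'\subset K\cap64k^2T$ with $N(K,2K')\le2^{3k}$.*

*Proof.* Put $d=k+1$, $R=(4d)^2\le64k^2$ and $K_1=K$. Given $K_i$, choose $x_i\in K_i$ and $y_i\in T^\circ$ maximizing $R_i=\langle x_i,y_i\rangle$, and put
$$K_{i+1}=\{x\in K_i:|\langle x,y_i\rangle|\le1\}.$$
Then $K_i\subset R_iT$, and the $R_i$ are nonincreasing. Let $l$ be the number of indices $i\le d$ with $R_i>R$.

Consider the points
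$$\frac1d\sum_{i\le l}t_iy_i\in T^\circ,\qquad t_i\in[0,1]\cap\frac{4d}{R_i}\mathbb Z.$$
Take two different coefficient vectors, and let $j$ be the last index at which they differ. Since $|\langle x_j,y_i\rangle|\le1$ for $i<j$, the values of the two points at $x_j$ differ by at least $4-1>2$. So no translate of $K^\circ$ contains both. It follows that
$$2^k\ge\prod_{i\le l}\frac{R_i}{4d}\ge\prod_{i\le l}\sqrt{R_i}\ge8^l.$$
Thus $\prod_{i\le l}R_i\le4^k$ and $l\le k<d$. In particular, $K'=K_{l+1}$ is contained in $RT$.

If $A-A\subset2K_i$ with $i\le l$, then $\langle\cdot,y_i\rangle$ has oscillation at most $2R_i$ on $A$. Therefore $A$ splits into at most $\lceil R_i\rceil\le2R_i$ sets $A'$ with $A'-A'\subset2K_{i+1}$. Starting from $A=K$, we obtain $N(K,2K')\le2^l4^k\le2^{3k}$. ∎

**Proof of Theorem A.** Take $K'$ from Lemma 5. Since $K'\subset K$, we have $N(T^\circ,(K')^\circ)\le2^k$. Apply Proposition 4 to $K'$, with $R=64k^2$ and with $5h$ in place of $h$. This gives
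$$\log N(K,(80h+32)T)\le3k+1+5hk\,(2^{12}k^5)^{1/(5h)}\le31hk^{1+1/h},$$
which proves (a).

By scaling, (a) gives $e_{32hk^{1+1/h}}(E,F)\le112h\,e_k(F^*,E^*)$ for all norms $E,F$ on $\mathbb R^n$. Lemma 3 then gives (b), in both directions. For (3), take $h=\lfloor\log2k\rfloor$, so that $k^{1/h}\le2$. ∎

Corollary 2 follows from (3), its counterpart with $u$ and $u^*$ interchanged, and the monotonicity of entropy numbers.

Theorem A also removes the factor $\log\log(2+n)$ from (2). Use part (a) with $h=\lfloor\log2n\rfloor$ when $\log N(T^\circ,K^\circ)\le n$, and use [KM] otherwise.

## 4. Proof of Theorem B

The scheme of this section is due to [O]. It uses multilinear forms, a logarithmic function of a graph distance, and pivots replaced by class representatives. In [O], the auxiliary cost of encoding an approximant is exponential in the number of partitions, which is $n$ below. We reduce it to a polynomial in $n$ by a sampling argument, and this produces the power gap. We give the whole proof.

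Fix $L\ge2$ and put $h=3^L$. For an integer $r\ge h^8$ put
$$D=r^h,\qquad n=2hLD,\qquad\beta=r^{(h+1)^2+1},\qquad q=2^\beta.$$
Then $n\le r^{h+1}$ and $\beta\ge3h^2n^{h+1}$. In particular, $q\ge\beta^2>h^2n^{2h}$.

Let $V$ be the $D$-dimensional space of $h$-linear forms on $\mathbb F_q^r$. Call $A\subset[n]$ *large* if $|A|\ge(1-1/L)n$. Given subspaces $W_i\subset V$, write $W_\sigma=\sum_{i\in\sigma}W_i$, with $W_\emptyset=0$.

**Lemma 6.** *There are subspaces $W_1,\dots,W_n\subset V$ of codimension at most $hr^{h-1}$ with the following property. For every nonzero $v\in V$ there is a large set $A$ such that $v\notin W_\sigma$ whenever $\sigma\subset A$ and $|\sigma|\le h$.*

*Proof.* Choose $t_1,\dots,t_n\in\mathbb F_q^r$ independently and uniformly. For $\sigma=\{i_1<\dots<i_h\}$ write $v(\sigma)=v(t_{i_1},\dots,t_{i_h})$.

If $v\ne0$, fixing the arguments one at a time shows that $\mathbb P(v(\sigma)=0)\le h/q$. These events are independent for disjoint sets $\sigma$. So the probability that some nonzero $v$ vanishes on $2D$ pairwise disjoint $h$-sets is at most
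$$q^Dn^{2hD}(h/q)^{2D}=(h^2n^{2h}/q)^D<1.$$
Fix vectors $t_i$ for which this does not happen. Let $W_i$ consist of the forms that vanish whenever one of their arguments equals $t_i$. Its codimension is at most $hr^{h-1}$.

Given $v\ne0$, take a maximal disjoint family of $h$-sets on which $v$ vanishes, and let $A$ be the complement of its union. Fewer than $2Dh=n/L$ indices are removed, so $A$ is large. Suppose $v\in W_\sigma$ with $\sigma\subset A$ and $|\sigma|\le h$. Enlarge $\sigma$ to an $h$-subset of $A$. Then $v(\sigma)=0$, contradicting maximality. ∎

For large $A$, define a metric on $V$ with values in $\{0,\dots,h\}$ by
$$d_A(x,y)=\min\big(\{h\}\cup\{|\sigma|:\sigma\subset A,\ x-y\in W_\sigma\}\big).$$
Put $\psi(t)=\max\{0,1-L^{-1}\log_3(1+t)\}$. This function is nonincreasing and satisfies
$$\psi(0)=1,\qquad\psi(h)=0,\qquad\psi(3t+2)\ge\psi(t)-1/L.$$
Let $\mathcal F\subset\ell_\infty(V)$ be the convex hull of the functions $f_{A,y}=\psi(d_A(\cdot,y))$, where $A$ is large and $y\in V$. Write
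$$m=\log|V|=r^h\beta=r^E,\qquad E=h^2+3h+2\le2h^2.$$

**Lemma 7.** *The set $\mathcal F$ is covered by at most $2^{h^3m/r}$ balls of radius $4/L$.*

*Proof.* Let $f=\mathbb Ef_{A,y}$ for a random pair $(A,y)$. By averaging, there is an index $i$ with $\mathbb P(i\notin A)\le1/L$.

*Pivots.* We choose points $z_1,z_2,\dots\in V$ successively. Let $\rho=\min_ld_A(z_l,y)$, with $\rho=h$ before any point is chosen. If some $x$ satisfies $\mathbb P(d_A(x,y)<\rho)>1/L$, add it to the list. This lowers $\mathbb E\rho$ by more than $1/L$, so the process stops after at most $s=hL$ steps. Pad the list arbitrarily to length $s$.

Let $z_l'$ be the representative of $z_l+W_i$ in a transversal of $V/W_i$ fixed in advance. Put
$$\tilde d_{A,y}(x)=\min_{l\le s}\big(d_A(x,z_l')+d_A(z_l',y)\big).$$
Fix $x$ and write $d=d_A(x,y)$. We always have $\tilde d_{A,y}(x)\ge d$. With probability at least $1-2/L$, we have both $i\in A$ and $d_A(z_l,y)\le d$ for some $l$. In that case $d_A(z_l',y)\le d+1$ and $d_A(x,z_l')\le2d+1$, so $\tilde d_{A,y}(x)\le3d+2$. Hence
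$$\|f-\tilde f\|_\infty\le3/L,\qquad\text{where }\tilde f=\mathbb E\,\psi(\tilde d_{A,y}).$$

*Sampling.* The functions $\tilde d_{A,y}$ depend on $x$ only through the truth values of the statements $x-z_l'\in W_\sigma$, for $l\le s$ and $|\sigma|<h$. There are at most $2^{sn^h}$ patterns of truth values.

Take $J=L^2sn^h$ independent copies of $(A,y)$, and average the corresponding functions $\psi(\tilde d_{A,y})$. By Hoeffding's inequality, the probability that this average differs from $\tilde f$ by more than $1/L$ somewhere is at most $2\cdot2^{sn^h}e^{-2J/L^2}<1$. So some such average is within $4/L$ of $f$.

*Counting.* This average is determined by $i$, by the points $z_l'$, and, for each sample, by the set $A$ and the $s$ numbers $d_A(z_l',y)$. The logarithm of the number of possibilities is at most
$$shr^{h-1}\beta+\log n+J\big(n+s\log(h+1)\big).$$
We have $J\le h^2n^h$ and $s\log(h+1)\le n$. So the last two terms total at most $3h^2n^{h+1}\le\beta$, and the whole sum is at most $(h^2L+1)r^{h-1}\beta\le h^3m/r$. ∎

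**Proof of Theorem B.** Let $u$ map the unit vectors of a finite-dimensional $\ell_1$ space onto all the differences $f_{A,y}-f_{A',y'}\in\ell_\infty(V)$. The image of the unit ball is $\mathcal F-\mathcal F$. By Lemma 7,
$$e_k(u)\le8/L\qquad\text{whenever }k\ge3h^3r^{E-1}.$$
For $x\ne y$, Lemma 6 gives a large $A$ with $d_A(x,y)=h$. The function $f_{A,x}-f_{A,y}$ equals $1$ at $x$ and $-1$ at $y$. Thus the $2^m$ points $u^*\delta_x$ are at mutual distance at least $2$, and $e_m(u^*)\ge1$.

Given $k$ with $\log k\ge27h^3$, let $r$ be the largest integer with $3h^3r^{E-1}\le k$. Since $k\ge h^{16h^2}\ge h^{8E}$, we have $r\ge h^8$, as required. Since $r\ge E$, maximality gives
$$k<3h^3(r+1)^{E-1}\le9h^3r^{E-1}.$$
Therefore $m/k\ge r/(9h^3)\ge\sqrt r$. Also $k\le m\le r^{2h^2}$. Hence $m\ge k^{1+1/(4h^2)}\ge k^{1+\delta}$. ∎

For large $k$, the choice $L+1=\lfloor\log_{27}\log k\rfloor$ gives $k^\delta\ge2^{(\log k)^{1/3}}\ge64\log2k$. So the factor in (3) cannot be $o(\log\log k)$.

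**Proof of Corollary 1.** If condition 2 holds, then for some fixed $h$ we have $\phi(k)\ge32hk^{1+1/h}$ for all large $k$, and Theorem A applies. For the finitely many remaining $k$, use $\|u^*\|=\|u\|\le2^{k-1}e_k(u)$, which follows by covering a segment.

If condition 2 fails, then for every $L$ there are arbitrarily large $k$ with $\phi(k)\le k^{1+9^{-L-1}}$. Theorem B then forces $a\ge L/8$ for every $L$. ∎

## 5. Proofs of Theorems C and D

We first prove Theorem D for K-convex norms by a variational argument. We then remove K-convexity by adapting Pisier's interpolation bootstrap [Pi2] to a pair of norms.

### Tools

For an operator $v$ from a finite-dimensional Hilbert space $H$ to a normed space, put $\ell(v)=(\mathbb E\|vg\|^2)^{1/2}$, where $g$ is a standard Gaussian vector in $H$. This is a norm, and
$$\|v\|\le\ell(v)\le\sqrt{\dim H}\,\|v\|,\qquad\ell(vS)\le\ell(v)\|S\|.$$
The K-convexity constant $\kappa(Y)$ is the norm of the projection of Gaussian $L_2(Y)$ onto its linear part. It satisfies $\kappa(Y^*)=\kappa(Y)$. We use four known facts; see [Pi3, Chapters 2, 3 and 5].

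* **(F1)** (Sudakov; Pajor and Tomczak-Jaegermann.) $\max\{e_j(v),e_j(v^*)\}\le Cj^{-1/2}\ell(v)$.
* **(F2)** (Figiel and Tomczak-Jaegermann.) For $z:Y\to\ell_2^n$,
$$\ell(z^*)\le\kappa(Y)\sup\{\operatorname{tr}(zv):v:\ell_2^n\to Y,\ \ell(v)\le1\}.$$
* **(F3)** (Pisier [Pi1].) If $Y$ has type $p>1$, then $\kappa(Y)$ is bounded in terms of $p$ and the type constant.
* **(F4)** (Volume comparison.) The $j$th singular value of an operator $S$ between Euclidean spaces is at most $2e_j(S)$. The identity of a space of dimension at most $d$ has $e_j\le4\cdot2^{-(j-1)/d}$.

For $v:X\to Y$ define
$$\tau(v)=\inf\ell(b)\,\ell(a^*),$$
where the infimum runs over factorizations $v=ba$ through finite-dimensional Hilbert spaces.

Clearly $\|v\|\le\tau(v)$, and $\tau(v)\le C\|v\|$ if $\operatorname{rank}v\le2$. Normalizing $\ell(b)=\ell(a^*)$ and taking direct sums shows that $\sqrt\tau$ is subadditive. The Hilbert space can always be taken of dimension $\operatorname{rank}v$, by projecting onto the orthogonal complement of $\ker b\cap aX$ in $aX$.

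### The K-convex case

In this subsection, $u:X\to Y$ is the identity of $\mathbb R^n$ and $e_j(u)\le w_j$ for an $(\alpha,\gamma)$-regular sequence $w$. We assume $\kappa(X),\kappa(Y)\le\kappa$. Constants in $\lesssim$ depend only on $\alpha,\gamma,\kappa$.

**Lemma 8.** *For every integer $j\ge1$ there is $r_j:X\to Y$ with $\operatorname{rank}(u-r_j)\le2j$ and $\tau(r_j)\lesssim jw_j$.*

*Proof.* If $n\le2j$, take $r_j=0$. Otherwise, fix an even integer $P=P(\alpha)>0$ with $1/P<\alpha-1$. For invertible $a:X\to\ell_2^n$ and $b:\ell_2^n\to Y$, write $u=b\Delta a$. Let $s_1\ge\dots\ge s_n>0$ be the singular values of $\Delta$. We minimize
$$\mathcal J(a,b)=j\ln\ell(a^*)+j\ln\ell(b)+\frac1P\sum_{i=1}^n\ln(1+s_i^P).$$

*The minimum is attained.* Replacing $(a,b)$ by $(ta,b/t)$, we may assume $\ell(a^*)=\ell(b)=\sqrt\Lambda$. Then $s_n\ge(\Lambda\|u^{-1}\|)^{-1}$, so
$$\mathcal J\ge\max\{j\ln\Lambda,\ (j-n)\ln\Lambda-n\ln\|u^{-1}\|\}.$$
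On a sublevel set of $\mathcal J$, the number $\Lambda$ is therefore bounded above and away from zero. Hence $a$, $b$ and $\Delta$ are bounded there. So are $a^{-1}=u^{-1}b\Delta$ and $b^{-1}=\Delta au^{-1}$. The normalized sublevel sets are thus compact.

*First-order conditions.* Take a normalized minimizer. After orthogonal changes of coordinates, $\Delta=\operatorname{diag}(s_i)$. Put
$$p_i=\frac{s_i^P}{1+s_i^P},\qquad A=\operatorname{diag}(p_i).$$
Replace $b$ by $b(\mathrm{Id}+tS)$, so that $\Delta$ becomes $\Delta_t=(\mathrm{Id}+tS)^{-1}\Delta$. The last term of $\mathcal J$ becomes
$$P^{-1}\ln\det\big(\mathrm{Id}+(\Delta_t\Delta_t^*)^{P/2}\big).$$
This is smooth in $t$, with derivative $-\operatorname{tr}(AS)$ at $0$. Taking $S=\mathrm{Id}$ gives
$$\sum_ip_i=j.\tag{8}$$
For general $S$, use $\ell(b+tbS)\le\ell(b)+t\ell(bS)$ and let $t\downarrow0$. This gives
$$\operatorname{tr}(AS)\le j\,\ell(bS)/\sqrt\Lambda.$$
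By (F2), $\ell((Ab^{-1})^*)\le\kappa j/\sqrt\Lambda$. The same argument for $u^*=a^*\Delta b^*$ gives $\ell(a^{-1}A)\le\kappa j/\sqrt\Lambda$.

*The bound on $\Lambda$.* The operator
$$A\Delta A=(Ab^{-1})\,u\,(a^{-1}A)$$
has $i$th singular value $p_i^2s_i\ge p_i^{2+1/P}$. Use (F4), multiplicativity with index $\lceil i/3\rceil$ in each factor, and (F1). We get
$$p_i^{2+1/P}\lesssim\frac{j^2}{\Lambda i}\,w_{\lceil i/3\rceil}.$$
For $i>j/2$, regularity of $w$ turns this into
$$p_i^{2+1/P}\lesssim\frac{jw_j}\Lambda\Big(\frac ji\Big)^{1+\alpha}.$$
Now $p_i\le1$ and $1+\alpha>2+1/P$. So (8) gives
$$\frac j2\le\sum_{i>j/2}p_i\lesssim j\Big(\frac{jw_j}\Lambda\Big)^{1/(2+1/P)}.$$
Thus $\Lambda\lesssim jw_j$.

By (8), at most $2j$ of the $s_i$ exceed $1$. Let $\Delta'$ be $\Delta$ with those entries replaced by zero. Then $r_j=b\Delta'a$ satisfies $\operatorname{rank}(u-r_j)\le2j$ and $\tau(r_j)\le\Lambda$. ∎

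**Proposition 9.** *Under the assumptions of this subsection, there is a Euclidean norm $H$ with $e_j(X,H),\,e_j(H,Y)\lesssim\sqrt{w_j}$ for all $j$.*

*Proof.* Put $u_0=u-r_1$ and $u_i=r_{2^{i-1}}-r_{2^i}$ for $i\ge1$. Then $u=\sum_iu_i$ is a finite sum. With $\omega_i=\sqrt{w_{2^i}}$, we have
$$\operatorname{rank}u_i\le3\cdot2^i,\qquad\tau(u_i)\lesssim2^i\omega_i^2.$$
For $i=0$, this uses $\operatorname{rank}u_0\le2$ and $\|u_0\|\lesssim w_1$.

Factor $u_i=b_ia_i$ through a Hilbert space $H_i$ with $\dim H_i\le3\cdot2^i$ and $\ell(b_i),\ell(a_i^*)\lesssim2^{i/2}\omega_i$. Then $u=ba$, where
$$a=(a_i)_i:X\to\bigoplus_iH_i,\qquad b=\sum_ib_i:\bigoplus_iH_i\to Y.$$
Let $(c,c_i)$ denote either $(a,a_i)$ or $(b,b_i)$. By (F1),
$$e_l(c_i)\lesssim(2^i/l)^{1/2}\omega_i.\tag{9}$$

Fix an integer $t\ge0$ and put $\varepsilon=(\alpha-1)/2$. For $i>t$, let $l_i=\lfloor2^{t-\varepsilon(i-t)}\rfloor$. By (9) and regularity,
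$$e_{l_i+1}(c_i)\lesssim2^{(1+\varepsilon)(i-t)/2}\omega_i\le2^{-\varepsilon(i-t)/2}\omega_t.$$
For $i\le t$, let $l_i=2^i+3\cdot2^i\lceil\gamma\rceil(t-i)$. By (9), (F4) and regularity,
$$e_{l_i+1}(c_i)\le e_{2^i+1}(c_i)\,e_{l_i-2^i+1}(\mathrm{Id}_{H_i})\lesssim2^{-\gamma(t-i)}\omega_i\le2^{-\gamma(t-i)/2}\omega_t.$$
We have $\sum_il_i\le C2^t$ with $C=C(\alpha,\gamma)$. Additivity therefore gives $e_{1+C2^t}(c)\lesssim\omega_t$. Also $\|c\|\lesssim\sum_i2^{i/2}\omega_i\lesssim\omega_0$. By regularity, $e_j(c)\lesssim\sqrt{w_j}$ for all $j$.

Since $ba=u$, the map $a$ is injective. Define $\|x\|_H=\|ax\|$. Then $e_j(H,Y)\le e_j(b)$, and orthogonal projection onto $aX$ gives $e_j(X,H)\le e_j(a)$. ∎

### Removing K-convexity

We need the following standard consequence of interpolation theory.

**Lemma 10.** *Let $X$ be a norm and $H$ a Euclidean norm on $\mathbb R^n$, and let $0<\theta<1$. There is a norm $X_\theta$ with $\kappa(X_\theta)\le C(\theta)$ such that, for every norm $Z$ on $\mathbb R^n$,*
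$$e_{2j-1}(Z,X_\theta)\le2\,e_j(Z,X)^{1-\theta}e_j(Z,H)^\theta,$$
$$e_{2j-1}(X_\theta,Z)\le2\,e_j(X,Z)^{1-\theta}e_j(H,Z)^\theta.$$

*Proof.* Complexify $H$ as a Hilbert space, and complexify $X$ by $\|z\|=\sup_\varphi\|\operatorname{Re}(e^{i\varphi}z)\|_X$. Let $X_\theta$ be the restriction to $\mathbb R^n$ of the complex interpolation norm $[X_{\mathbb C},H_{\mathbb C}]_\theta$; see [BL, Chapters 4 and 5].

Interpolating type $1$ with type $2$ shows that $X_\theta$ has type $p$, where $1/p=1-\theta/2$, with an absolute constant. So (F3) bounds $\kappa(X_\theta)$. The interpolation property also gives
$$\|x\|_{X_\theta}\le\|x\|_X^{1-\theta}\|x\|_H^\theta,\qquad\|y\|_{X_\theta^*}\le\|y\|_{X^*}^{1-\theta}\|y\|_{H^*}^\theta.$$
The first inequality yields the first entropy estimate, by intersecting a cover in $X$ with a cover in $H$.

The second inequality shows, by comparing support functions, that $B_{X_\theta}\subset t^\theta B_X+t^{\theta-1}B_H$ for every $t>0$. Adding covers and taking $t=e_j(H,Z)/e_j(X,Z)$ yields the second entropy estimate. ∎

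**Proof of Theorem D.** From now on, constants in $\lesssim$ depend only on $\alpha$ and $\gamma$. Regularity of $w$ lets us absorb any bounded dilation of the index into these constants. Put
$$M=\inf_H\ \sup_j\ \frac{\max\{e_j(X,H),e_j(H,Y)\}^2}{w_j},$$
where $H$ runs over the Euclidean norms on $\mathbb R^n$. This number is finite by (F4), and it is at least $e_1(X,Y)/w_1>0$. We must show that $M\lesssim1$.

Choose $H$ with $e_j(X,H),\,e_j(H,Y)\le\sigma_j:=\sqrt{2Mw_j}$ for all $j$. Let $\theta=(\alpha-1)/(2\alpha)$, so that $\alpha(1-\theta)>1$. Form $X_\theta$ and $Y_\theta$ using this $H$. Lemma 10 gives
$$e_j(X,X_\theta)\lesssim\sigma_j^\theta,\qquad e_j(Y_\theta,Y)\lesssim\sigma_j^\theta,\tag{10}$$
and
$$e_j(X,Y_\theta)\lesssim w_j^{1-\theta}\sigma_j^\theta,\qquad e_j(H,Y_\theta)\lesssim\sigma_j^{1-\theta}.$$
One more application, with $Z=Y_\theta$, gives
$$e_j(X_\theta,Y_\theta)\lesssim w_j^{(1-\theta)^2}\sigma_j^{2\theta(1-\theta)}\lesssim M^{\theta(1-\theta)}w_j^{1-\theta}.$$
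The last sequence is $(\alpha(1-\theta),\gamma(1-\theta))$-regular, and $X_\theta,Y_\theta$ have K-convexity constants at most $C(\theta)$. By Proposition 9 there is a Euclidean norm $H'$ such that
$$\max\{e_j(X_\theta,H'),e_j(H',Y_\theta)\}^2\lesssim M^{\theta(1-\theta)}w_j^{1-\theta}.$$
Composing with (10), we obtain
$$\max\{e_j(X,H'),e_j(H',Y)\}^2\lesssim M^{2\theta-\theta^2}w_j.$$
By the definition of $M$, this gives $M\lesssim M^{1-(1-\theta)^2}$. Hence $M\lesssim1$. ∎

**Proof of Theorem C.** (a) By Lemma 3, it suffices to show that $e_j(X,Y)\le w_j$ for all $j$ implies $e_j(Y^*,X^*)\lesssim w_j$, for norms $X,Y$ on $\mathbb R^n$.

Take $H$ from Theorem D. By [AMS], inequality (1) holds with universal constants for operators into or from a Hilbert space. Hence
$$e_j(Y^*,H^*)\lesssim\sqrt{w_j},\qquad e_j(H^*,X^*)\lesssim\sqrt{w_j}.$$
Multiplicativity finishes the proof of (a).

Applying (a) to multiples of the regular sequence $\max\{(m/j)^\alpha,(m/j)^\gamma\}$ gives, for all $1<\alpha\le\gamma$ and all integers $m\ge1$,
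$$e_m(u^*)\le C(\alpha,\gamma)\,\sup_{j\ge1}\ \min\{(j/m)^\alpha,(j/m)^\gamma\}\,e_j(u).\tag{11}$$
The same holds with $u$ and $u^*$ interchanged.

(b) Suppose $e_j(u)\asymp w_j$. By (a), $e_j(u^*)\le Cw_j$. Apply the interchanged form of (11) with exponents $\alpha-\varepsilon>1$ and $\gamma+\varepsilon$, for a small $\varepsilon>0$.

The left side is at least $cw_m$. The $j$th term of the supremum is at most $C\min\{j/m,m/j\}^\varepsilon w_m$. So the supremum may be restricted to $m/B\le j\le Bm$, for an integer $B$ independent of $m$. This gives $e_{\lceil m/B\rceil}(u^*)\ge c'w_m$. Taking $m=Bj$ yields $e_j(u^*)\ge c''w_j$. The converse is symmetric.

(c) The $\ell_{p,q}$ quasi-norm of $(e_j(u))$ is equivalent to the $\ell_q$ quasi-norm of $(2^{i/p}e_{2^i}(u))_{i\ge0}$. Choose $\varepsilon>0$ with $\alpha=1/p-\varepsilon>1$, and put $\gamma=1/p+\varepsilon$. Then (11) gives
$$2^{t/p}e_{2^t}(u^*)\le C\sup_{i\ge0}\,2^{-\varepsilon|i-t|}\,2^{i/p}e_{2^i}(u).$$
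For $q=\infty$ this is the required bound. For $q<\infty$, raise both sides to the power $q$, replace the supremum by a sum, and sum over $t$. The reverse inequality is symmetric. ∎

**Remark.** Theorem D fails for every $\alpha<1$, so extending Theorem C to that range requires a different method.

To see this, let $v:\ell_1^n\to\ell_\infty^n$ be given by a Hadamard matrix with entries $\pm1$. Sampling columns and using Hoeffding's inequality gives $e_j(v)\le Cj^{-1/2}\log n$. For $1/2\le\alpha<1$, the operator $u=n^{1/2-\alpha}v/\log n$ therefore satisfies $e_j(u)\le Cj^{-\alpha}$, where (F4) handles $j>n$. But every factorization $v=ba$ through a Hilbert space has $\|a\|\|b\|\ge\sqrt n$, since the matrix has trace norm $n^{3/2}$. For $u$, the corresponding lower bound is $n^{1-\alpha}/\log n$, which is unbounded. The example with $\alpha=1/2$ also covers all smaller $\alpha$.
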